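# The Johansson–Molloy theorem for triangle-free and linear hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every triangle-free $k$-uniform hypergraph of maximum degree $\Delta$ has list chromatic number at most $(1+o(1))((k-1)\Delta/\log\Delta)^{1/(k-1)}$. For $k\ge3$ we prove the same bound for the DP-chromatic number of every linear $k$-uniform hypergraph. This bound is the shattering threshold, previously reached for hypergraphs of girth at least five. The results settle conjectures of Molloy and of Dhawan, Methuku and Vo. They follow from one color-degree theorem, whose graph case settles a conjecture of Cambie and Kang.

## 1. Introduction

All hypergraphs are finite and all logarithms are natural. Put
$$\Phi_k(\Delta)=\left(\frac{(k-1)\Delta}{\log\Delta}\right)^{1/(k-1)}.$$
A hypergraph is *linear* if two edges share at most one vertex, and *uncrowded* if it has no Berge cycle of length 2, 3 or 4. As in [CM, LP], a *triangle* consists of three vertices $x,y,z$ and three edges that meet $\{x,y,z\}$ in exactly $\{x,y\}$, $\{y,z\}$ and $\{x,z\}$. Triangle-free hypergraphs need not be linear.

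### Previous results

Improving Johansson's theorem [J], Molloy [M] proved that triangle-free graphs satisfy $\chi_\ell\le(1+o(1))\Phi_2(\Delta)$. Bernshteyn [B] extended this to DP-coloring. For $k\ge3$ the best known results were as follows.

* **Uncrowded hypergraphs.** Yu and Zhang [YZ1] and Dhawan, Methuku and Vo [DMV] proved $\chi_\ell\le(1+o(1))\Phi_k(\Delta)$. Yu and Zhang also treated DP-coloring.
* **Triangle-free hypergraphs.** Cooper and Mubayi [CM] for $k=3$, and Li and Postle [LP] in general, proved $\chi_\ell=O_k(\Phi_k(\Delta))$. For fractional coloring, [YZ2] gives the constant $\frac{k}{k-1}k^{1/(k-1)}$. Molloy conjectured in 2019 that $\chi\le(1+o(1))\Phi_3(\Delta)$ for 3-uniform hypergraphs that are both linear and triangle-free (see [DMV]).
* **Linear hypergraphs.** Frieze and Mubayi [FM] proved $\chi=O_k(\Phi_k(\Delta))$. Dhawan, Methuku and Vo [DMV] obtained the constant $(\frac{4k-5}{k-2})^{1/(k-1)}$ and conjectured that it can be replaced by 1. They point out that for list coloring even $o(\Delta^{1/(k-1)})$ was unknown.

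For graphs, Cambie and Kang [CK] conjectured that the Molloy–Bernshteyn bound holds with $\Delta$ replaced by the maximum color-degree. Anderson, Bernshteyn and Dhawan [ABD] proved this up to a factor $4+o(1)$.

### New results

A *conflict system of rank $k$* is a hypergraph $H$ on a set $X$ of *colors*, with edge sizes between 2 and $k$, together with a partition of $X$ into *lists* $X_v$. Two distinct colors are *adjacent* if they lie in a common edge. We require:

**(M)** Each color is adjacent to no color in its own list, and to at most one color in any other list.

An *independent transversal* is a set that contains one color from each list and contains no edge.

Given weights $p_x>0$, write $p(A)=\sum_{x\in A}p_x$ and $p_A=\prod_{x\in A}p_x$. We use the same notation for other indexed quantities, and abbreviate $A\cup\{x\}$ and $A\setminus\{x\}$ to $A+x$ and $A-x$. Define
$$\kappa(S)=\sum_{e\supseteq S}p_{e\setminus S},\qquad \kappa^*(S)=\sum_{e\supsetneq S}p_{e\setminus S},\qquad D_x=\kappa(\{x\}),$$
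where $e$ ranges over edges. For $x\ne z$, let $\Gamma(x,z)$ be the sum of $p_A$ over all $A\subseteq X\setminus\{x,z\}$ such that $A+x$ and $A+z$ are both edges.

**Theorem 1.** *For every $k\ge2$ there is $C=C(k)$ such that the following holds for every $\varepsilon\in(0,1)$ and all $q\ge q_0(k,\varepsilon)$. Take a conflict system of rank $k$ with lists of size $q$, and give every color weight $1/q$. Suppose that*
$$D_x=\sum_{e\ni x}q^{1-|e|}\le(1-\varepsilon)\log q\qquad\text{for all }x,$$
*and that one of the following holds:*

*(a) $H$ is triangle-free;*

*(b) $\kappa^*(S)\le(\log q)^{-C}$ whenever $|S|\ge2$, and $\Gamma(x,z)\le(\log q)^{-C}$ whenever $x\ne z$.*

*Then there is an independent transversal.*

**Corollary 2.** *Fix $k\ge2$. Let $G$ be $k$-uniform with maximum degree at most $\Delta$, where $\Delta\to\infty$.*

1. *If $G$ is triangle-free, then $\chi_\ell(G)\le(1+o(1))\Phi_k(\Delta)$.*
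2. *If $k\ge3$ and $G$ is linear, then $\chi_\ell(G)\le\chi_{\rm DP}(G)\le(1+o(1))\Phi_k(\Delta)$.*
3. *Let $f=(\log\Delta)^{C+1}$. Suppose that each $j$-set lies in at most $\Delta^{(k-j)/(k-1)}/f$ edges for $2\le j<k$, and that the links of any two vertices share at most $\Delta/f$ sets of size $k-1$. Then $\chi_\ell(G)\le(1+o(1))\Phi_k(\Delta)$.*

Parts 1 and 2 each imply Molloy's conjecture, and part 2 proves the conjecture of [DMV] on linear hypergraphs. For example, every Steiner triple system on $n$ points has $\chi\le(1+o(1))\sqrt{n/\log n}$; the previous constant was $\sqrt7$ [DMV]. Part 3 is a hypergraph analogue of the small-codegree theorems for graphs in [CJMS, BDMW]. Random hypergraphs show that these bounds cannot be improved by more than a factor $k^{1/(k-1)}$ (see [DMV]).

**Corollary 3.** *Fix $\varepsilon\in(0,1)$ and $k\ge 2$, and let $d,q$ be sufficiently large.*

1. *A DP-cover of a graph is colorable if its cover graph is triangle-free with maximum degree at most $d$, and its lists have size at least $(1+\varepsilon)d/\log d$.*
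2. *A $q$-fold DP-cover of a linear triangle-free hypergraph of rank at most $k$ is colorable if $\sum_\ell d_\ell/q^\ell\le(1-\varepsilon)\log q$. Here $d_\ell$ is the maximum color-degree in edges of size $\ell+1$.*

Part 1 is the Cambie–Kang conjecture, in the stronger form where only the cover is assumed triangle-free. Part 2 proves [YZ1, Conjecture 5.1] to first order. We do not obtain the $O(\log\log q)$ error term proposed there.

*Proof of the corollaries.* The colors are the pairs (vertex, available color), and the edges of $H$ are the forbidden colorings of edges of $G$.

For list coloring, $H$ is a disjoint union of copies of induced subhypergraphs of $G$, and (M) holds. In a DP-cover, the forbidden colorings of any one edge are pairwise disjoint. So if $G$ is linear, then $H$ is linear and satisfies (M). If $G$ is also triangle-free, so is $H$.

For $q=\lceil(1+\varepsilon)\Phi_k(\Delta)\rceil$ we have $\Delta/q^{k-1}\le(1+o(1))(1+\varepsilon)^{-1}\log q$. Case (a) now gives Corollaries 2(1) and 3. In Corollary 2(2) we have $\kappa^*(S)\le1/q$ and $\Gamma=0$. In Corollary 2(3) both quantities are at most $(\log\Delta)/f\le(\log q)^{-C}$. So case (b) applies to both. ∎

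### The method

We run a nibble with martingale weights, as in [J]. The growth of $\log p_x$ is balanced in expectation by the decrease of $D_x$. However, when there are many 4-cycles, $D_x$ is not concentrated. We show that its large fluctuations come from certain *dense spots*. We occasionally multiply the weights of a spot by a large factor and delete its heavy neighbors. This benefits the colors in the spot. If the logarithm of the factor is geometrically distributed, it costs the other colors almost nothing.

Several ingredients have precedents. Reweighting dense parts of a graph to increase a potential is central to OpenAI's proof of the Ajtai–Erdős–Komlós–Szemerédi conjecture (see the account in [DDMNS]). Geometric random scales are familiar from network decompositions [LS]. Codegree reduction is used in [CM, LP]. The one-sided variance argument in Section 8 follows [CJMS].

## 2. The invariant

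Fix $k$, $\varepsilon$ and one of the cases (a), (b), and let $q$ be large. Constants in $O(\cdot)$ and $\Omega(\cdot)$ may depend on $k$ and $\varepsilon$. Those in $O_k(\cdot)$ depend only on $k$. Set
$$L=\log q,\quad \lambda=\exp(-\sqrt L),\quad \theta=(\log L)^4,\quad J=\lceil2(\log L)^2\rceil,\quad M_j=L^{12j}.$$

Let $K=M_J$ in case (a) and $K=L$ in case (b). The symbol $\Lambda$ denotes a power of $K$ whose exponent depends only on $k$; it may change between occurrences. The step size is $h=K^{-C_0}$, where $C_0=C_0(k)$ is so large that $\Lambda h\le1/L$ for each of the finitely many occurrences of $\Lambda$. None of their exponents depends on $C_0$. Since $\log K=O((\log L)^3)$, the number $\lambda$ is smaller than every fixed power of $h$.

Choose constants $\sigma_0\in(0,1/2)$ and $\beta>0$ with
$$(1+2\sigma_0)^k(1-\varepsilon)\le1-\varepsilon/2,\qquad (1+2\sigma_0)\tanh\frac{\varepsilon}{3\beta}>1+\sigma_0 .$$
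Let $g(s)=\tanh(s/(\beta L))$. This function is increasing, $g(0)=0$, $|g|\le1$, and
$$g'=O(L^{-1}),\quad |g''|=O(L^{-2})\ \text{ on }\mathbb R,\qquad g'=\Omega(L^{-1})\ \text{ on }[0,3L].\tag{1}$$

For a weighted conflict system, define the *slack* of a color and the *mass* and *potential* of a list by
$$s_x=\log(\lambda/p_x)-D_x,\qquad m_v=p(X_v),\qquad P_v=\sum_{x\in X_v}p_xg(s_x).$$

Let $\sigma_0\le\sigma\le9kL$. In case (b), put $\eta_j=\eta_j(\sigma)=L^{-C_2j}(\sigma/\sigma_0)^{C_1}$ for $1\le j\le k$. Here $C_1=C_1(k)$ is chosen in Section 8, and $C_2=C_0+C_1+4k+3$. Then
$$\eta_1\le L^{-4k-2}h,\qquad \eta_{j+1}\le L^{-4k-2}h\,\eta_j.\tag{2}$$

A weighted conflict system of rank $k$ with lists of size at most $q$ is *$\sigma$-good* if:

* **(G1)** $p_x\ge q^{-2}$ and $s_x>0$ for all $x$.
* **(G2)** $P_v\ge1+\sigma$ and $m_v\le m(\sigma):=2(\sigma/\sigma_0)^{3/2}$ for all $v$.
* **(G3)** $\kappa(S)\le1$ whenever $|S|\ge2$.
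* **(G4)** In case (a), $H$ is triangle-free. In case (b), $\Gamma(x,z)\le\eta_1$ for $x\ne z$, and $\kappa^*(S)\le\eta_{|S|}$ for $2\le|S|\le k$.

**Lemma 4 (cleaning).** *Suppose a system with lists of size at most $q$ satisfies (G2) and (G4), with $P_v\ge1+\sigma+1/q$ for all $v$. Then there is a $\sigma$-good system each of whose independent transversals is one of the original system.*

*Proof.* Delete all colors with $p_x<q^{-2}$ or $s_x\le0$, together with their edges. The remaining slacks do not decrease, so each potential falls by at most $1/q$. It remains to arrange (G3).

In case (b), delete every edge that properly contains another edge. Then $\kappa(S)=1$ if $S$ is an edge, and $\kappa(S)=\kappa^*(S)\le1$ for all other $S$ with $|S|\ge2$.

In case (a), take an inclusion-maximal $S$ violating (G3), and replace all edges containing $S$ by the single edge $S$. This reduces the number of edges, preserves (M), and creates no new independent set. No $D_x$ increases, because for $x\in S$ we remove $p_{S-x}\kappa(S)$ and add $p_{S-x}$.

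Suppose this creates a triangle on $x,y,z$, say with $S\cap\{x,y,z\}=\{x,y\}$. The old edges containing $S+z$ contribute $p_z\kappa(S+z)\le p_z<1<\kappa(S)$ to $\kappa(S)$. So some old edge contains $S$ and avoids $z$, which gives a triangle in the old hypergraph, a contradiction. Repeat until (G3) holds. ∎

The rest of the paper proves the following proposition.

**Proposition 5.** *Let $\sigma_0\le\sigma\le8kL$ and $\sigma'=\sigma\exp(0.8h)$. If every $\sigma'$-good system has an independent transversal, then so does every $\sigma$-good system.*

We use the Lovász Local Lemma in this form: finitely many events determined by independent variables can all be avoided if, for each event, the probabilities of the events sharing a variable with it (including itself) sum to at most $1/4$.

*Proof of Theorem 1.* First consider a $\sigma$-good system with $\sigma\ge8kL$. By (G1), $D_x\le2L$. Choose a color independently from each list, taking $x\in X_v$ with probability $p_x/m_v$. Every mass is at least $\sigma$. So the probabilities of choosing all of $e$, summed over the edges $e$ meeting $X_v$, total at most
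$$\sum_{x\in X_v}\frac{p_x}{m_v}\frac{D_x}{\sigma}\le\frac1{4k}.$$
The local lemma gives an independent transversal. By repeated use of Proposition 5, every $\sigma_0$-good system has one.

Now give each color of the system in Theorem 1 the weight $(1+2\sigma_0)/q$. Then $D_x\le(1-\varepsilon/2)L$, so $s_x\ge\varepsilon L/3$. Hence $P_v\ge1+\sigma_0+1/q$ and $m_v\le2$. With $C=kC_2+1$, condition (G4) also holds. Apply Lemma 4. ∎

## 3. Probabilistic tools

Let $(\xi_i)$ be finitely many independent Bernoulli variables with means $a_i\in[0,1]$. For a function $F$ on the discrete cube, let $\partial_iF=F|_{\xi_i=1}-F|_{\xi_i=0}$. Define
$$[F]=h^{-1}\sum_ia_i|\partial_iF|_\infty+h^{-2}\sum_{i\ne j}a_ia_j|\partial_i\partial_jF|_\infty,\qquad \|F\|=|F|_\infty+[F].$$
Both are seminorms.

**Lemma 6.** *We have*
$$\Big|\mathbb EF-F(0)-\sum_ia_i\partial_iF(0)\Big|\le h^2[F].$$
*Moreover, $\|F_1F_2\|\le2\|F_1\|\|F_2\|$ and $\|g(F)\|\le(1+[F])^2$.*

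*Proof.* Switching the variables on one at a time gives
$$\Big|F(\xi)-F(0)-\sum_i\xi_i\partial_iF(0)\Big|\le\sum_{j<i}\xi_i\xi_j|\partial_i\partial_jF|_\infty.$$
Take expectations. The product bound follows from the discrete Leibniz rule. Since $|g|,|g'|,|g''|\le1$, we have $|\partial_ig(F)|\le|\partial_iF|_\infty$ and
$$|\partial_i\partial_jg(F)|\le|\partial_i\partial_jF|_\infty+|\partial_iF|_\infty|\partial_jF|_\infty.$$
These give the last bound. ∎

**Lemma 7.** *Suppose $|\partial_iF|\le d_i$. Put $V=\sum_ia_id_i^2$ and $d=\max_id_i$. For $t>0$,*
$$\mathbb P(F\ge\mathbb EF+t)\le\exp\big(-t^2/(2V+dt)\big).$$
*If $F$ is nonincreasing in every variable, the same holds with $d=\max_ia_id_i$.*

*Proof.* The $i$th increment of the Doob martingale is $\xi_i-a_i$ times a conditional average of $\partial_iF$. It is at most $d$ in either case, and its conditional variance is at most $a_id_i^2$. Freedman's inequality [F] bounds the upper tail of a martingale with increments at most $d$ and total conditional variance at most $V$ by $\exp(-t^2/(2V+2dt/3))$. ∎

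The next lemma is the moment argument of [JOR].

**Lemma 8.** *Let $Q=\sum_B\alpha_B\xi_B$ have nonnegative coefficients and degree at most $2k$. Put*
$$E'(Q)=\max_{T\ne\varnothing}\sum_{B\supseteq T}\alpha_Ba_{B\setminus T}.$$
*Then $Q\le3\mathbb EQ+L^{4k+1}E'(Q)$ with probability at least $1-\exp(-L^2)$.*

*Proof.* Let $n=\lceil L^2\rceil$. If $|W|\le2kn$, grouping the terms by $B\cap W$ gives
$$\sum_B\alpha_Ba_{B\setminus W}\le\mathbb EQ+(2kn)^{2k}E'(Q).$$
Expand $\mathbb EQ^n$ and sum over one factor at a time. This bounds $\mathbb EQ^n$ by the $n$th power of the right side. Apply Markov's inequality. ∎

The random scale is chosen using the numbers
$$\gamma=1/\log L,\qquad \nu_j=\gamma(1-\gamma)^{j-1}\quad(1\le j\le J).$$
Since $(1-\gamma)^J\le L^{-2}$, we have $1-L^{-2}\le\sum_j\nu_j\le1$.

**Lemma 9 (random scale).** *For $0\le s\le2L$ and $c\ge0$,*
$$\sum_{j=1}^J\nu_j\,\frac{g(s)-g(s-M_jc)}{M_j}\le(1+O(L^{-2}))\,g'(s)\,c.$$

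*Proof.* Assume $c>0$, and let $\psi(u)=(g(s)-g(s-u))/(ug'(s))$. We must bound $\sum_j\nu_j\psi(M_jc)$. By (1) and $|g|\le1$:

* $\psi(u)\le1+O(L^{-2})$ for $0<u\le1/L$;
* $\psi(u)=O(1)$ for all $u>0$;
* $\psi(u)\le1/2$ for $u\ge L^2$.

At most one index $i$ has $M_ic\in(1/L,L^2)$. If there is none, we are done. Otherwise,
$$\sum_j\nu_j(\psi(M_jc)-1)\le O(L^{-2})+O(\nu_i)-\tfrac12\big((1-\gamma)^i-(1-\gamma)^J\big).$$
Since $\gamma\to0$, the term $O(\nu_i)$ is at most $\frac12(1-\gamma)^i$. So the right side is at most $O(L^{-2})$. ∎

## 4. Dense spots

From now on, fix a $\sigma$-good system with $\sigma\le8kL$. Write $X(x)$ for the list containing $x$, and put
$$N(x)=\{y:\{x,y\}\in H\},\qquad N^+(x)=N(x)\cup X(x).$$
Thus $N(x)$ records only edges of size two. Write $\kappa(x,z)=\kappa(\{x,z\})$ for $x\ne z$, and set $\kappa(x,x)=0$. By (G1) and (G2),
$$p_x\le\lambda,\qquad p(N(x))\le D_x\le2L,\qquad 0<s_x\le2L,\qquad 1\le m_v\le L^2.$$
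By (G3), no edge contains another, and $\kappa(x,y)=1$ for $y\in N(x)$.

When a color $x$ is fixed, we write
$$c_z=p_z\kappa(x,z).$$
For $z\neq x$, this is the contribution to $D_x$ of the edges through $z$. We have $c_z\le p_z$ and $c(X)\le2kL$.

In case (a), *no edge contains two colors of $N(y)$*. Indeed, such an edge cannot contain $y$, since it would then properly contain an edge. So it would complete a triangle.

Consequently, in both cases,
$$p(N^+(z)\cap N^+(z'))\le1/L\qquad\text{for adjacent }z,z'.\tag{3}$$
To see this, note that by (M) the intersection lies in $(N(z)\cap N(z'))\cup\{z,z'\}$. The set $N(z)\cap N(z')$ is empty in case (a), and has weight at most $\Gamma(z,z')\le\eta_1$ in case (b).

For $Z\subseteq X$, let
$$Y_Z=\{y:p(N(y)\cap Z)\ge L^{-7}\}.$$
A *spot* is a nonempty set $Z$, contained in $N(y_0)$ for some $y_0$, such that
$$p(N(z)\cap Y_Z)\ge\theta\qquad\text{for all }z\in Z.$$
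In case (a), let $\mathcal Z$ be a maximal family of disjoint spots. In case (b), let $\mathcal Z=\varnothing$. Put $U=\bigcup\mathcal Z$. By disjointness, each color lies in $Y_Z$ for at most $2L^8$ members $Z$ of $\mathcal Z$.

**Lemma 10 (variance outside the spots).** *For every color $x$,*
$$\sum_{y\notin U}p_y\,c(N(y)\setminus U)^2=O(\theta^2L).$$

*Proof.* In case (b), the sum equals
$$\sum_{z,z'}c_zc_{z'}\,p(N(z)\cap N(z'))\le\eta_1(2kL)^2+4kL^2\lambda\le1.$$

Consider case (a). For $Y\subseteq X$, let $W(Y)=\{z\notin U:p(N(z)\cap Y)>2\theta\}$. We claim that
$$p(W(Y))\le L^{-7}p(Y)^2.\tag{4}$$

Write $E(Z,Y)=\sum_{z\in Z}p_z\,p(N(z)\cap Y)$, which is symmetric in $Z$ and $Y$. Fix $y_0$ and let $Z=N(y_0)\cap W(Y)$. Starting from $(Z',Y')=(Z,Y)$, repeatedly remove

* a color $z$ from $Z'$ if $p(N(z)\cap Y')<\theta$, or
* a color $y$ from $Y'$ if $p(N(y)\cap Z')<L^{-7}$.

If this stopped with $Z'\ne\varnothing$, then $Y'\subseteq Y_{Z'}$, and $Z'$ would be a spot disjoint from $U$. So all of $Z$ is removed. Adding up the decreases of $E(Z',Y')$ gives
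$$2\theta p(Z)\le E(Z,Y)\le\theta p(Z)+L^{-7}p(Y).$$
Hence $p(N(y_0)\cap W(Y))\le L^{-7}p(Y)$ for every $y_0$. Multiplying by $p_{y_0}$ and summing over $y_0\in Y$ gives $E(W(Y),Y)\le L^{-7}p(Y)^2$. This proves (4), since $E(W(Y),Y)\ge p(W(Y))$.

Now put $\varphi_y=c(N(y)\setminus U)$. Then $\varphi_y\le2L$ and $\sum_yp_y\varphi_y\le4kL^2$. Define
$$Y_1=\{y:\varphi_y\ge1/L\},\qquad Y_2=\{z:\kappa(x,z)\ge1/L\}.$$
We have $p(Y_1)=O(L^3)$ and $p(Y_2)=O(L^2)$. By (4), $p(W(Y_1))=O(L^{-1})$ and $p(W(Y_2))=O(L^{-3})$. Therefore
$$\sum_{y\in Y_1}p_y\varphi_y=\sum_{z\notin U}c_z\,p(N(z)\cap Y_1)\le2\theta c(X)+2L\,p(W(Y_1))=O(\theta L).$$
For $y\notin U\cup W(Y_2)$ we also have
$$\varphi_y\le p(N(y)\cap Y_2)+p(N(y))/L\le2\theta+2.$$
So the colors of $Y_1\setminus(U\cup W(Y_2))$ contribute $O(\theta^2L)$ to $\sum_{y\notin U}p_y\varphi_y^2$. Those outside $Y_1$ contribute $O(L)$, and those in $W(Y_2)$ contribute $O(1/L)$. ∎

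## 5. One round

Let $r=L^3h$. We use three kinds of independent Bernoulli variables.

* **Activations.** For $y\in X_v$, the variable $\xi_y$ has mean $a_y=hp_y/m_v$ if $y\notin U$, and $a_y=0$ if $y\in U$. Thus $a_y\le hp_y$ and $a(X_v)\le h$. We call $y$ *active* if $\xi_y=1$.
* **Boosts.** For $Z\in\mathcal Z$ and $1\le j\le J$, the variable $\xi_{Z,j}$ has mean $a_{Z,j}=r\nu_j/M_j$.
* **Drift.** The variable $\xi_0$ has mean $a_0=1$. It lets us treat deterministic changes with Lemma 6. Outside Section 6 we simply set $\xi_0=1$.

Define
$$\tau_x=a(N^+(x))-a_x/p_x,\qquad t_x=\tau_x-(1+1/L)\,r\,\mathbf 1_U(x).$$
Then $|t_x|\le\Lambda h$ and $\tau_x\le a(N(x))+h$.

Let $\mu_x=1+\sum_jM_j\xi_{Z,j}$ if $x\in Z\in\mathcal Z$, and $\mu_x=1$ if $x\notin U$. Put
$$\chi_x=\prod_{y\in N(x)}(1-\xi_y)\prod_{\substack{Z\in\mathcal Z\\x\in Y_Z}}\prod_j(1-\xi_{Z,j}),\qquad \omega_x=\prod_{y\in X(x)}(1-\xi_y).$$
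The new weights are
$$\hat p_x=p_x\exp(t_x\xi_0)\,\mu_x\chi_x .$$
They always satisfy $0\le\hat p_x\le\Lambda p_x$.

**The residual system.** Call a list *finished* if it has an active color that lies in no fully active edge. Choose one such color from every finished list. The chosen colors form an independent set $I$.

Let $X'$ consist of the colors $x$ in unfinished lists such that $\hat p_x>0$ and no edge $e\ni x$ has $e-x$ fully active. Put
$$H'=\{e\setminus I:e\in H,\ e\subseteq I\cup X'\}.$$
Give $X'$ the weights $\hat p$ and the lists $X_v\cap X'$, for $X_v$ unfinished. Primes denote quantities in this system.

Every edge of $H'$ has size at least two. Condition (M) is inherited, and so is triangle-freeness in case (a). An independent transversal of $H'$, together with $I$, is an independent transversal of $H$.

**An approximation to the new potential.** Define
$$\hat D_x=\sum_{e\ni x}\ \prod_{z\in e-x}\hat p_z\omega_z+\sum_{y\notin N(x)}\kappa(x,y)\xi_y,$$
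$$\hat s_x=\log(\lambda/p_x)-t_x\xi_0-\log\mu_x-\hat D_x,\qquad F_x=\hat p_x\,g(\hat s_x),\qquad \hat P_v=\sum_{x\in X_v}F_x.$$

The error involves only second-order events. Let $b_z=\sum_j\xi_{Z,j}$ if $z\in Z\in\mathcal Z$, and $b_z=0$ if $z\notin U$. Set
$$\begin{aligned}
R^1_x&=\sum_{e\ni x}\ \sum_{B\subseteq e-x,\ |B|\ge2}\xi_B\,p_{(e-x)\setminus B},\\
R^2_x&=\sum_{e\ni x}\ \sum_{y\in e-x}\xi_y\,p_{e-x-y}\Big(h+\sum_{z\in e-x-y}b_z\Big),\\
R^3_x&=\sum_zp_z\kappa(x,z)\sum_{f\in H:\ f\cap X(z)\ne\varnothing}\xi_f,
\end{aligned}$$
and let $R_v=\sum_{x\in X_v}p_x(R^1_x+R^2_x+R^3_x)$.

**Lemma 11.** *Every unfinished list satisfies $P'_v\ge\hat P_v-\Lambda R_v$.*

*Proof.* Let $x\in X'$. We bound the contribution to $D'_x$ of each edge $e\ni x$ with $e\subseteq I\cup X'$, according to $B=e\cap I$.

* Suppose $B=\varnothing$. If $\omega_z=1$ for all $z\in e-x$, the contribution is the corresponding term of the first sum in $\hat D_x$. Otherwise, for some $z\in e-x$, the unfinished list $X(z)$ has an active color. That list then meets a fully active edge. Such edges $e$ contribute at most $\Lambda R^3_x$ in total.
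* Suppose $B=\{y\}$. Then $|e|\ge3$, so $y\notin N(x)$. The contribution is at most $\xi_y\,p_{e-x-y}(1+\Lambda(h+\sum_{z\in e-x-y}b_z))$. These terms are covered by the second sum in $\hat D_x$ together with $\Lambda R^2_x$.
* The edges with $|B|\ge2$ contribute at most $\Lambda R^1_x$.

Thus $s'_x\ge\hat s_x-\Lambda(R^1_x+R^2_x+R^3_x)$. Since $g$ is increasing and 1-Lipschitz,
$$\hat p_xg(s'_x)\ge F_x-\Lambda p_x(R^1_x+R^2_x+R^3_x).$$

Now let $x\in X_v\setminus X'$. Either $\hat p_x=0$, or $e-x$ is fully active for some edge $e\ni x$ of size at least three, in which case $R^1_x\ge1$. Either way $F_x\le\Lambda p_xR^1_x$. Sum over $x\in X_v$. ∎

## 6. The expected potential

**Lemma 12.** *For every list,*
$$\mathbb E\hat P_v\ge P_v+h(P_v-1)-O(h\theta^2m_v/L),\qquad \mathbb E\hat p(X_v)\le\exp(h)\,m_v.$$

*Proof.* By independence,
$$\mathbb E\hat p_x\le p_x\exp(t_x)\,(1+r\mathbf 1_U(x))\exp(-a(N(x)))\le p_x\exp(h).$$
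This proves the second bound.

Each of $\mu_z$, $\log\mu_z$, $\chi_z$ and $\omega_z$ is bounded by $\Lambda$, and depends only on variables whose means sum to at most $\Lambda h$. So each has $\|\cdot\|\le\Lambda$. The same bound holds for $t_z\xi_0$ and $\exp(t_z\xi_0)$. The second sum in $\hat D_x$ has $[\,\cdot\,]\le2kL$. Lemma 6 therefore gives $[\hat s_x]\le\Lambda$ and $\|F_x\|\le\Lambda p_x$.

Fix $x\in X_v$, and abbreviate $g=g(s_x)\in(0,1)$ and $g'=g'(s_x)$. Since $F_x(0)=p_xg$, Lemma 6 gives
$$\frac{\mathbb EF_x}{p_x}=g+\sum_ia_i\frac{\partial_iF_x(0)}{p_x}+O(\Lambda h^2).\tag{5}$$
We estimate the three kinds of terms in the sum.

*Drift.* By Taylor's theorem, the term $i=0$ equals
$$t_xg-g'\Big(t_x+\sum_zc_zt_z\Big)+O(\Lambda h^2).$$
Up to $O(\Lambda h^2)$, this is at least $T_1+T_2$, where
$$T_1=\tau_xg-g'\Big(\tau_x+\sum_zc_z\tau_z\Big),\qquad T_2=(1+1/L)\,r\,\big(g'c(U)-g\mathbf 1_U(x)\big).$$

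*Activations.* If $y\in N(x)$, then $\partial_yF_x(0)/p_x=-g$. If $y\notin N(x)$, it equals $g(s_x+u_y)-g$, where
$$u_y=\sum_{\substack{e\ni x\\(e-x)\cap N^+(y)\ne\varnothing}}p_{e-x}\ -\ \kappa(x,y).$$
By (1), $g(s_x+u_y)-g\ge g'u_y-O(u_y^2/L^2)$.

For every edge $e\ni x$, inclusion–exclusion and (3) give
$$a\Big(\bigcup_{z\in e-x}N^+(z)\setminus N(x)\Big)\ge\sum_{z\in e-x}a(N^+(z))-k^2h/L.$$
Also,
$$\sum_{y\notin N(x)}a_y\kappa(x,y)=\sum_zc_z\frac{a_z}{p_z}-a(N(x)).$$
The relation $z\in N^+(y)$ is symmetric, and $D_x\le2L$. It follows that
$$\sum_{y\notin N(x)}a_yu_y\ge\sum_zc_z\tau_z+a(N(x))-O(h)\ge\sum_zc_z\tau_z+\tau_x-O(h).\tag{6}$$

For the quadratic terms, use
$$|u_y|\le c(N(y)\setminus U)+c(N(y)\cap U)+\big(c(X(y))+\kappa(x,y)\big).$$
The first summand is handled by Lemma 10, because $a_y=0$ on $U$. The second is at most $2L$, and its sum against $a_y$ is at most $2Lh\,c(U)$. The third is at most 2 by (M), and its sum against $a_y$ is $O(hL)$. Hence
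$$\sum_{y\notin N(x)}a_yu_y^2=O\big(h\theta^2L+hL^2c(U)\big).\tag{7}$$

By (6) and (7), the activation terms together with $T_1$ total at least
$$g\cdot\big(a(X_v)-a_x/p_x\big)-O\big(h\theta^2/L+h\,c(U)\big).\tag{8}$$

*Boosts.* These occur only in case (a), where every edge meets each $Z\in\mathcal Z$ at most once. In particular $Z\cap Y_Z=\varnothing$. There are three possibilities for $Z$.

1. Suppose $x\in Z$. Switching on $\xi_{Z,j}$ multiplies the weight of $x$ by $1+M_j$. It increases no term of $\hat D_x$, and it removes edges $\{x,y\}$ with $y\in Y_Z$ that contribute at least $\theta$. Since $\log(1+M_J)\le\theta/2$, the slack rises by at least $\theta/2$. By (1), the terms for this $Z$ total at least
$$r\sum_j\nu_j\,g(s_x+\theta/2)\ge r\big(g+\Omega(\theta/L)\big).$$
2. Suppose $x\in Y_Z$. Then $\partial_{Z,j}F_x(0)/p_x\ge-1$. There are at most $2L^8$ such $Z$, so together they contribute at least $-2L^8r/M_1=-2h/L$.
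3. Suppose $x\notin Z\cup Y_Z$. Switching on $\xi_{Z,j}$ leaves the weight of $x$ unchanged and lowers its slack by at most $M_jc(Z)$. By Lemma 9, all such $Z$ together contribute at least $-(1+O(L^{-2}))\,r\,g'c(U)$.

Recall that $r=L^3h$ and $g'=\Omega(1/L)$. The boost terms together with $T_2$ therefore total at least
$$h\mathbf 1_U(x)+\Omega(Lh)\,c(U).\tag{9}$$
This also holds in case (b), where all these terms vanish.

The last term of (9) absorbs the error $O(h\,c(U))$ in (8). So (5) gives
$$\mathbb EF_x\ge p_xg(s_x)(1+a(X_v))-a_x+hp_x\mathbf 1_U(x)-O(p_xh\theta^2/L).$$
Summing over $x\in X_v$, we obtain
$$\mathbb E\hat P_v\ge P_v+a(X_v)(P_v-1)+h\,p(X_v\cap U)-O(h\theta^2m_v/L).$$
Finally, $a(X_v)=h(1-p(X_v\cap U)/m_v)$ and $P_v-1\le m_v$. This proves the first bound. ∎

## 7. Concentration

**Lemma 13.** *For every list, with probability at least $1-3\exp(-L^2)$,*
$$\hat P_v\ge\mathbb E\hat P_v-h^2,\qquad \hat p(X_v)\le\mathbb E\hat p(X_v)+h^2,\qquad R_v\le\Lambda h^2.$$

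*Proof.* Put
$$\kappa_v(z)=\sum_{x\in X_v}p_x\kappa(x,z),\qquad w_z=p_z\big(\kappa_v(z)+\mathbf 1_{X_v}(z)\big).$$
By (M) and (G3),
$$\kappa_v(z)\le\lambda,\qquad w(N(y))\le(2L+1)\lambda,\qquad w(X)\le(2kL+1)m_v\le\Lambda.$$
A spot $Z$ lies in some $N(y_0)$. Hence $w(Z)\le\Lambda\lambda$ and
$$w(Y_Z)\le L^7\sum_{z\in Z}p_z\,w(N(z))\le\Lambda\lambda.$$

Changing a variable on which $\hat p_x$ depends changes $F_x$ by at most $\Lambda p_x$. Changing any other variable changes $F_x$ by at most $\Lambda p_x$ times the change in $\hat D_x$. So the differences of both $\hat P_v$ and $\hat p(X_v)$ are bounded by
$$d_y=\Lambda\Big(\kappa_v(y)+w(N(y))+\sum_{z\in X(y)}p_z\kappa_v(z)\Big),\qquad d_{Z,j}=\Lambda\,w(Z\cup Y_Z).$$
Each $d_i$ is at most $\Lambda\lambda$. Interchanging the order of summation gives $\sum_ia_id_i\le\Lambda h\,w(X)\le\Lambda$. By Lemma 7, each of the first two assertions fails with probability at most $\exp(-h^4/(\Lambda\lambda))\le\exp(-L^2)$.

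For the third assertion, the definitions give
$$\mathbb ER^1_x\le2^kh^2D_x,\qquad \mathbb ER^2_x\le kh(h+kr)D_x,\qquad \mathbb ER^3_x\le2kL\cdot2L^3h^2.$$
So $\mathbb ER_v\le\Lambda h^2$. We check that $E'(R_v)\le\Lambda\lambda$. Fix a nonempty set $T$ of variables, and consider the three parts of $R_v$ in turn.

* In the first part, $T$ must consist of activations. By (M), at most one $x\in X_v$ contributes, and it contributes at most $2^kp_x\kappa(T+x)\le2^k\lambda$.
* In the second part, if $T$ contains an activation $y$, the contribution is at most $\Lambda\kappa_v(y)$. Otherwise $T$ must be a single boost $(Z,j)$, and the contribution is at most $k\,w(Z)$.
* In the third part, the coefficient of each $\xi_f$ is at most $kL^2\lambda$. So the contribution is at most $kL^2\lambda\,\kappa(T)\le\Lambda\lambda$.

Since $\Lambda\lambda\le h^2$, Lemma 8 completes the proof. ∎

## 8. Codegrees in case (b)

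In this section $U=\varnothing$, and $\hat p_A\le2p_A$ whenever $|A|\le k$.

**Lemma 14.** *Fix $S$ with $2\le|S|<k$, or fix $x\ne z$. With probability at least $1-2\exp(-L^2)$, the value of $\kappa^*(S)$ in the residual system is at most $(1+O_k(h))\eta_{|S|}$. Likewise, the residual value of $\Gamma(x,z)$ is at most $(1+O_k(h))\eta_1$.*

*Proof.* Let $\eta$ be the relevant bound, $\eta_{|S|}$ or $\eta_1$. We separate the old terms, which come from edges disjoint from $I$, from the new ones.

*Old terms.* Write the original quantity as $\sum_{A\in\mathcal A}p_A\le\eta$. By (G3), $\sum_{A\ni y}p_A\le\lambda$ for every $y$. The old terms total at most $F=\sum_{A\in\mathcal A}\hat p_A$.

Let $N(A)=\bigcup_{y\in A}N(y)$. Distinct colors $y,y'$ satisfy $a(N(y)\cap N(y'))\le h\eta_1$. So
$$\mathbb E\hat p_A\le p_A\exp\big(t(A)-a(N(A))\big)\le p_A\exp(kh+k^2h\eta_1).$$
Thus $\mathbb EF\le(1+2kh)\eta$.

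The function $F$ is nonincreasing in the activations. Its differences are bounded by $d_y=2\sum_{A:\,y\in N(A)}p_A\le2\eta$. Separating disjoint from intersecting pairs $A,A'$ gives
$$\sum_ya_yd_y^2=4\sum_{A,A'}p_Ap_{A'}\,a(N(A)\cap N(A'))\le4h\big(k^2\eta_1\eta^2+2k^2L\lambda\eta\big)=O_k(h\eta_1\eta^2).$$
Also $a_yd_y\le2h\lambda\eta$. By the monotone case of Lemma 7 and by (2),
$$\mathbb P(F\ge\mathbb EF+h\eta)\le\exp(-\Omega(h/\eta_1))\le\exp(-L^2).$$

*New terms in $\kappa^*(S)$.* These total at most $2Q$, where
$$Q=\sum_{e\supsetneq S}\ \sum_{\varnothing\ne B\subsetneq e\setminus S}\xi_B\,p_{e\setminus(S\cup B)}.$$
We have $\mathbb EQ\le2^kh\eta_{|S|}$ and $E'(Q)\le2^k\eta_{|S|+1}$. By Lemma 8 and (2), $Q=O_k(h\eta)$ with probability at least $1-\exp(-L^2)$.

*New terms in $\Gamma(x,z)$.* Such a term has $A+x=e\setminus I$ and $A+z=f\setminus I$ for edges $e,f$ with $x\in e\setminus f$ and $z\in f\setminus e$. Write $e^-=e-x$ and $f^-=f-z$. The new terms total at most $2Q$, where $Q=\sum p_A\xi_B$. This sum runs over all $(e,f,A)$ with $x\in e\setminus f$, $z\in f\setminus e$ and
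$$\varnothing\ne A\subseteq e^-\cap f^-,\qquad B:=(e^-\cup f^-)\setminus A\ne\varnothing.$$

First, $\mathbb EQ\le2^kh\sum p_{e^-\cup f^-}$, summed over the pairs with $e^-\cap f^-\ne\varnothing$. The pairs with $e^-=f^-$ contribute at most $\eta_1$ to this sum. For the pairs with $f^-\not\subseteq e^-$, fix $e$ and $W=e^-\cap f^-$. The sum over $f$ is then at most $p_{e^-}\kappa^*(W+z)\le p_{e^-}\eta_2$. These pairs and the symmetric ones contribute $O_k(L\eta_2)$. Hence $\mathbb EQ=O_k(h\eta_1)$.

Next fix $T\ne\varnothing$ and consider the terms with $T\subseteq B$. By symmetry it suffices to treat those for which $T$ meets $e^-$. For them,
$$p_Aa_{B\setminus T}\le p_{e^-\setminus T}\ p_{f^-\setminus(e^-\cup T)}.$$
For fixed $e$, group the edges $f$ by the nonempty set $f^-\cap(e^-\cup T)$. By (G3), the last factor sums to $O_k(1)$. Then group the edges $e$ by the nonempty set $W=e^-\cap T$. Since $A\subseteq e^-\setminus T$, each group contributes at most $\kappa^*(W+x)\le\eta_2$ to the sum of the first factor. So $E'(Q)=O_k(\eta_2)$.

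By Lemma 8 and (2), again $Q=O_k(h\eta)$ with probability at least $1-\exp(-L^2)$. ∎

The constant in $O_k(h)$ does not depend on $C_0$, $C_1$ or $C_2$. We choose $C_1$ so that the factor $1+O_k(h)$ in Lemma 14 is at most $\exp(0.8C_1h)=\eta_j(\sigma')/\eta_j(\sigma)$.

## 9. Proof of Proposition 5

Call the failure of Lemma 13 for a list a bad event. In case (b), also call each failure of Lemma 14 a bad event. We need only consider sets $S$ contained in an edge, and pairs $x,z$ lying in intersecting edges, since the other quantities vanish.

Form a graph on $X$ by joining colors that are adjacent or lie in the same list. By (G1), each color lies in at most $2Lq^{2k}$ edges. So this graph has maximum degree $q^{O(1)}$.

Place the variable $\xi_y$ at $y$, and the variable $\xi_{Z,j}$ at a color $y_0$ with $Z\subseteq N(y_0)$. Place each bad event at a color of the list, set or pair that it concerns. At most $q^{O(1)}$ events are placed at any color, and each event depends only on variables within bounded distance of it. Hence each event shares variables with at most $q^{O(1)}=\exp(O(L))$ others. Each has probability at most $3\exp(-L^2)$, so the local lemma gives an outcome with no bad event.

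Fix such an outcome. We have $m_v\le m(\sigma)=O(\sigma\sqrt L)$, so $\theta^2m_v/L=o(\sigma)$. By Lemmas 11–13, every unfinished list satisfies
$$P'_v\ge1+(1+h)\sigma-o(h\sigma)-\Lambda h^2\ge1+\sigma'+1/q$$
and
$$m'_v\le\exp(h)\,m(\sigma)+h^2\le\exp(1.2h)\,m(\sigma)=m(\sigma').$$

Condition (G4) holds for $\sigma'$, by inheritance in case (a) and by Lemma 14 in case (b). Lemma 4 turns the residual system into a $\sigma'$-good system. By hypothesis this has an independent transversal, and adding $I$ gives an independent transversal of $H$. This proves Proposition 5, and with it Theorem 1. ∎

## References

[ABD] J. Anderson, A. Bernshteyn, A. Dhawan, *Coloring graphs with forbidden almost bipartite subgraphs*, Random Structures Algorithms (2025).

[B] A. Bernshteyn, *The Johansson–Molloy theorem for DP-coloring*, Random Structures Algorithms 54 (2019), 653–664.

[BDMW] P. Bradshaw, A. Dhawan, A. Methuku, M. Wigal, *Toward Vu's conjecture*, preprint (2025).

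[CJMS] M. Campos, M. Jenssen, M. Michelen, J. Sahasrabudhe, *A new lower bound for sphere packing*, arXiv:2312.10026.

[CK] S. Cambie, R. J. Kang, *Independent transversals in bipartite correspondence-covers*, arXiv:2009.05428.

[CM] J. Cooper, D. Mubayi, *List coloring triangle-free hypergraphs*, Random Structures Algorithms 47 (2015), 487–519.

[DDMNS] E. Davies, A. Dhawan, A. Methuku, H. Nguyen, J. Seo, *Fractional colorings of $K_r$-free graphs with local demands*, arXiv:2611.04297.

[DMV] A. Dhawan, A. Methuku, M.-Q. Vo, *List coloring uncrowded hypergraphs at the shattering threshold*, arXiv:2606.18048.

[F] D. A. Freedman, *On tail probabilities for martingales*, Ann. Probab. 3 (1975), 100–118.

[FM] A. Frieze, D. Mubayi, *Coloring simple hypergraphs*, J. Combin. Theory Ser. B 103 (2013), 767–794.

[J] A. Johansson, *Asymptotic choice number for triangle free graphs*, manuscript (1996).

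[JOR] S. Janson, K. Oleszkiewicz, A. Ruciński, *Upper tails for subgraph counts in random graphs*, Israel J. Math. 142 (2004), 61–92.

[LP] L. Li, L. Postle, *The chromatic number of triangle-free hypergraphs*, arXiv:2202.02839.

[LS] N. Linial, M. Saks, *Low diameter graph decompositions*, Combinatorica 13 (1993), 441–454.

[M] M. Molloy, *The list chromatic number of graphs with small clique number*, J. Combin. Theory Ser. B 134 (2019), 264–284.

[YZ1] J. Yu, J. Zhang, *A polynomial criterion for DP-coloring of uncrowded hypergraphs*, arXiv:2607.05256.

[YZ2] J. Yu, J. Zhang, *Random independent sets in triangle-free and linear Berge-$C_4$-free hypergraphs*, arXiv:2610.06499.
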